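\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}

\title{\textbf{K3 periods and the $N$-body problem\\ at third post-Newtonian order}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The equations of motion of $N$ point masses in general relativity are known in closed form through the second post-Newtonian order, the last missing integral having been evaluated in 2026. We prove that for $N\geq4$ there is no closed form at the third order, and that no post-Newtonian change of variables produces one. This holds even if one admits multiple polylogarithms, elliptic integrals, and solutions of arbitrary linear differential equations of order at most six. The obstruction is a five-parameter family of K3 surfaces whose periods have connected differential Galois group $\SO_7$. We detect these periods in the four-body term of the Lagrangian by a residue at null collinear momenta, which can be computed from the four-graviton tree amplitude.
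\end{abstract}

\section*{Introduction}

\subsection{Context}

The slow motion of $N$ gravitating point masses is governed by integrals such as
\begin{equation}\label{star}
X(x_1,\ldots,x_4)=\int_{\R^3}\frac{d^3y}{|y-x_1|\,|y-x_2|\,|y-x_3|\,|y-x_4|},
\end{equation}
and, more generally,
\begin{equation}\label{fourier}
\int R(k)\,e^{ik\cdot x}\,d^3k_1\,d^3k_2\,d^3k_3,\qquad k\cdot x=\sum_{i=1}^4k_i\cdot x_i,\qquad \sum_{i=1}^4k_i=0 .
\end{equation}
Here the $x_i\in\R^3$ are positions of bodies, and $R$ is a rational function whose denominator is a product of factors $|k_I|^2$, where $k_I=\sum_{i\in I}k_i$. These integrals appear when the equations of motion are expanded in Newton's constant $G$ and in the inverse speed of light $c^{-1}$. The terms up to $c^{-2n}$ form the $n$th \textit{post-Newtonian} ($n$PN) approximation. We consider only its conservative part, for bodies without spin.

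At 1PN order the equations are those of Einstein, Infeld and Hoffmann \cite{EIH}. At 2PN order a potential coupling four bodies appears. It was written in terms of integrals by Ohta, Okamura, Kimura and Hiida \cite{OOKH}, and Sch\"afer \cite{Sch} evaluated the case of three bodies. The general case stayed open for fifty years, see \cite{Chu}, until Heinze, Sch\"afer and Br\"ugmann reduced it to a single integral \cite{HSB1} and then found that integral in closed form \cite{HSB2}. The corresponding result in harmonic coordinates is in \cite{Harm}.

At 3PN order the two-body equations are elementary \cite{Bl}. For general $N$ the diagrams were listed by Chu \cite{Chu}. Loebbert, Plefka, Shi and Wang \cite{LPSW} computed the terms of order $G^2$, which are again elementary, and noted that the terms of order $G^3$ require two unknown four-point integrals. This leaves the question of whether the 3PN equations can be written in closed form for all $N$.

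We show that they cannot. It would not be enough to prove that the individual integrals have no closed form. Indeed $X$ has none (Corollary \ref{cor-star}), and yet its derivatives occur already at 2PN order \cite[(12)--(14)]{HSB1}. One has to rule out cancellations between diagrams, and also the possibility that the offending terms are an artefact of the coordinates.

\subsection{Contents}

The first section fixes the definition of the Lagrangian and recalls the four-graviton amplitude. It also defines \textit{closed form} (Definition \ref{closed}): a function is of closed form if it is reached from rational functions by solving finitely many algebraic equations and linear differential systems of size at most six. For a function $F$ of the positions we write $\D F$ for the span of its partial derivatives over the rational functions.

The second section studies the function
\begin{equation}\label{varpi}
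\varpi(x)=\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{d\theta\,d\phi}{|x_1\cos^2\theta+x_2\sin^2\theta-x_3\cos^2\phi-x_4\sin^2\phi|}.
\end{equation}
It is a period of the K3 surface which covers the plane twice and is branched along four lines and a conic. In the third section we construct a residue whose non-vanishing shows that a derivative of $\varpi$ is a linear combination of Galois conjugates of a derivative of \eqref{fourier}. In the fourth section we compute this residue for general relativity, with the following result.

\begin{thm}\label{thm1}
The differential module $\D\varpi$ is irreducible of rank $7$, and its Galois group has identity component $\SO_7$. Let $W(x,v)$ be the coefficient of $G^3c^{-6}m_1m_2m_3m_4$ in the post-Newtonian Lagrangian, written as a quadratic form in the velocities. There is a differential operator $\Theta$ with constant coefficients, taking such quadratic forms to functions of the positions, such that:
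\begin{enumerate}
\item $\Theta$ annihilates $\sum_av_a\cdot\partial_{x_a}\Lambda$ for every $\Lambda(x,v)$ linear in $v$;
\item $\D(\Theta W)$ has finite rank and admits $\D\varpi$ as a quotient.
\end{enumerate}
In particular neither $\Theta W$ nor $W$ is of closed form.
\end{thm}

The fifth section removes the dependence on coordinates. We allow all changes of variables
\begin{equation}\label{change}
x'=x+\sum_{n\geq1}G^n\delta_n(x,v),\qquad x=(x_1,\ldots,x_N),\quad v=\dot x,
\end{equation}
where each $\delta_n$ is a polynomial in $v$ and $c^{-2}$ whose coefficients are arbitrary analytic functions on an open set of configurations. Changes of this kind are used to eliminate accelerations from Lagrangians, and to pass between harmonic and Arnowitt--Deser--Misner coordinates \cite{DS,DJS}. Our main result is:

\begin{thm}\label{thm2}
Let $N\geq4$, and fix masses with $m_2m_3m_4\neq0$. After any change of variables \eqref{change}, the 3PN equations of motion have a coefficient, of order at most three in $G$, which is not of closed form.
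\end{thm}

A Lagrangian or Hamiltonian with coefficients of closed form has equations of motion of closed form. Hence 2PN is the last order at which such a Lagrangian or Hamiltonian exists for all $N$. The value $m_1=0$ is allowed, so the theorem applies already to a test particle in the field of three masses.

Several ingredients of the proof are well known. Solvability by linear equations of bounded order was studied by Singer \cite{Si}. That maximal cuts of Feynman integrals solve their homogeneous differential equations is explained by Primo and Tancredi \cite{PT}, and residue maps are used by Tapu\v{s}kovi\'c \cite{T} to identify terms in the Galois coaction of one-loop graphs. For the use of scattering amplitudes in the $N$-body problem see Jones and Solon \cite{JS}. The monodromy argument of \S\ref{sec-k3} is that of Deligne and Andr\'e \cite{DK3,An}.

\section{Background and definitions}

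For complex vectors, $k\cdot k'$ and $|k|^2=k\cdot k$ denote the bilinear extension of the Euclidean product. Let $\mathcal R$ be the ring of rational functions on $\{k\in(\Cc^3)^4:\sum k_i=0\}$ whose denominators are products of the seven quadrics
\[
|k_1|^2,\ |k_2|^2,\ |k_3|^2,\ |k_4|^2,\ |k_1+k_2|^2,\ |k_1+k_3|^2,\ |k_1+k_4|^2 .
\]
An \textit{invariant} is a homogeneous element of $\mathcal R$ whose numerator is a polynomial in the products $k_i\cdot k_j$. Degrees are always degrees in $k$.

A \textit{Fourier integral} of $R\in\mathcal R$ is any tempered distribution in the nine differences $x_i-x_4$ which is given by \eqref{fourier} for some extension of $R$ across its real poles $k_I=0$. An infrared regularization chooses such an extension. Our results hold for every choice.

\subsection{The post-Newtonian Lagrangian}\label{sec-pn}

We use the standard formal construction \cite{GR,Chu,LPSW}. Expand the Einstein--Hilbert action and the actions of the point masses around the Minkowski metric $\mathsf g$, of signature $(-,+,+,+)$, and add the de Donder gauge-fixing term. Expand each propagator $(|k|^2-\omega^2/c^2)^{-1}$ in powers of $c^{-2}$, and sum the connected tree diagrams. These have bulk vertices, of valence at least three, and worldline vertices, each carrying one mass. Up to a total time derivative this defines
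\begin{equation}\label{lagr}
L=-\sum_am_ac^2\sqrt{1-|v_a|^2/c^2}+\sum_{n\geq1}G^nL_n,\qquad L_n=\sum_{j\geq0}c^{-2(n-1+j)}L_{n,j}.
\end{equation}
The term $L_{n,j}$ is homogeneous of degree $n+1$ in the masses, and the coefficient of a monomial in the masses involves only the corresponding bodies. It is a polynomial in the time derivatives of the positions, with $2j$ time derivatives in each term. Through 3PN order the coefficients of $L_1$ and $L_2$ are elementary functions of the positions \cite[\S\S V--VII]{LPSW}.

The \textit{3PN equations of motion} are the Euler--Lagrange equations of $L$ modulo $c^{-8}$, solved iteratively in $G$ so as to take the form
\begin{equation}\label{eom}
\ddot x=A(x,v)=\sum_{n\geq1}G^nA_n(x,v).
\end{equation}
They are polynomial in the masses, the velocities and $c^{-2}$.

By adding a total derivative we make $L_{3,1}$ a quadratic form in the velocities. Let $W$ be its coefficient of $m_1m_2m_3m_4$. A tree contributing to $W$ has one vertex on each of four distinct worldlines, so no self-field occurs. If momentum $k_i$ enters at the $i$th worldline, each edge carries some $k_I$. Since $W$ has the dimension of $|v|^2/|x|^3$, it is a Fourier integral of a function
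\begin{equation}\label{RW}
R_W(k,v)=\sum_{i,j}(v_i\cdot v_j)B_{ij}+\sum_{i,j,l,n}(v_i\cdot k_l)(v_j\cdot k_n)B_{ijln},
\end{equation}
where the $B_{ij}$ are invariants of degree $-6$ and the $B_{ijln}$ are invariants of degree $-8$. The terms of $L_3$ with a repeated mass involve at most three bodies, and the way they are regularized will play no role.

Let $\mathcal T(p;\varepsilon)$ be the sum of the amputated trees with four external gravitons, of four-momenta $p_i$ with $\sum p_i=0$, contracted with symmetric tensors $\varepsilon_i$. Its only denominators are $s_j=(p_1+p_j)^2$ for $j=2,3,4$. Put $\lambda=c^{-1}$, $\gamma_i=(1-\lambda^2|v_i|^2)^{-1/2}$, and
\begin{equation}\label{kin}
p_i=(\lambda\,k_i\cdot v_i,\ k_i),\qquad u_i=\gamma_i(1,\lambda v_i),\qquad \varepsilon_i=u_i\otimes u_i+\tfrac12\mathsf g .
\end{equation}

\begin{lemma}\label{lem-trees}
There is a constant $C\neq0$ such that, on the locus $\sum k_i\cdot v_i=0$,
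\[
R_W=C\,[\lambda^2]\,\frac{\mathcal T(p;\varepsilon)}{\prod_i\gamma_i\,p_i^2}+R',
\]
where $[\lambda^2]$ denotes the Taylor coefficient, and each term of $R'$ lacks at least one of the denominators $|k_1|^2,\ldots,|k_4|^2$.
\end{lemma}

\begin{proof}
Evaluate the diagrams on uniform motions. Then the $i$th source has frequency $k_i\cdot v_i$, and a total time derivative contributes a multiple of $\sum k_i\cdot v_i$. The stress tensor of the $i$th body is proportional to $\gamma_i^{-1}u_i\otimes u_i$, and the numerator of the de Donder propagator turns $u_i\otimes u_i$ into $\varepsilon_i$. Thus the trees in which all four worldline vertices are leaves give the first term. If the $i$th worldline vertex is not a leaf, each branch at this vertex contains another worldline vertex, so no edge separates $i$ from the three other bodies. Such a tree has no denominator $|k_i|^2$. The identity is algebraic, and so holds for complex $k$ and $v$ too.
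\end{proof}

\subsection{The four-graviton amplitude}\label{sec-amp}

Suppose the $p_i$ are complex null vectors with $s_2s_3s_4\neq0$. We use two classical facts \cite{DW,BG}; see also \cite{EH}.

First, on tensors satisfying the de Donder condition $\varepsilon_ip_i=\frac12(\operatorname{tr}\varepsilon_i)p_i$, the value of $\mathcal T$ does not change when a \textit{pure gauge} tensor $p_i\otimes q+q\otimes p_i$ is added to $\varepsilon_i$.

Second, let $\varepsilon_i=e_i\otimes e_i$, where $p_i$ and $e_i$ span a totally isotropic plane. Such planes form two families, which are the two helicities. Then $\mathcal T$ vanishes unless two of the planes lie in each family. If $\{i,j\}$ have one helicity and $\{l,n\}$ the other, then
\begin{equation}\label{mhv}
\mathcal T=C'\,\frac{Z_{ij}^2Z_{ln}^2}{s_2s_3s_4},\qquad Z_{ij}=(p_i\cdot p_j)(e_i\cdot e_j)-(p_i\cdot e_j)(p_j\cdot e_i),
\end{equation}
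with a universal constant $C'\neq0$. In spinor notation the numerator is a multiple of $\langle ij\rangle^4[ln]^4$.

\subsection{Closed forms and differential Galois groups}

Let $\K$ be the field of complex rational functions of the $3N$ coordinates.

\begin{defi}\label{closed}
A function is of \textit{closed form} if, on some open ball in $\Cc^{3N}$, it belongs to the last term of a tower $\K=\K_0\subset\cdots\subset\K_l$ of fields of meromorphic functions in which each step is of one of two kinds:
\begin{enumerate}
\item $\K_{j+1}$ is a finite extension of $\K_j$;
\item $\K_{j+1}$ is generated over $\K_j$ by the entries of an invertible matrix $Y$ of size at most $6$, such that $(\partial Y)Y^{-1}$ has entries in $\K_j$ for every partial derivative $\partial$.
\end{enumerate}
A polynomial in $v$ and $c^{-2}$ is of closed form if its coefficients lie in one such tower.
\end{defi}

All the $\K_j$ are stable under differentiation. Matrices of size one give exponentials, and unipotent matrices of size two give primitives of closed one-forms. Hence elementary functions, multiple polylogarithms, complete and incomplete elliptic integrals, and the hypergeometric functions of Gauss and Appell are of closed form whenever their arguments are. So are iterated integrals of closed one-forms built from them.

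If $\D F$ has finite dimension over $\K$, it is a differential module. Its solutions are the functions annihilated by every operator that annihilates $F$. We use Picard--Vessiot theory for such modules, as in \cite[Chapters 1, 2 and Appendix D]{vdPS}.

\begin{lemma}\label{lem-galois}
If $F$ is of closed form and $\D F$ has finite rank, then no quotient of $\D F$ has a Galois group with identity component $\SO_7$.
\end{lemma}

\begin{proof}
After shrinking the ball, let $E$ be the field generated by the solutions of $\D F$ and their derivatives. Put $H_j=\Gal(E\K_j/\K_j)$. Then $H_0\supset H_1\supset\cdots\supset H_l$, and $H_l$ fixes $F$. At a step of the first kind $H_{j+1}$ has finite index in $H_j$. At a step of the second kind it is normal, and $H_j/H_{j+1}$ is a quotient of $\Gal(\K_{j+1}/\K_j)\subset\mathrm{GL}_6$.

The smallest non-trivial representation of $\mathfrak{so}_7$ has dimension seven. By Levi's theorem, $\mathfrak{so}_7$ is therefore not a subquotient of $\mathfrak{gl}_6$. It follows by induction that every connected closed subgroup $S\subset H_0$ with Lie algebra $\mathfrak{so}_7$ lies in $H_l$, and so fixes $F$. Applying this to the conjugates of $S$, we see that $S$ fixes the whole orbit $H_0F$.

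This orbit spans the space of solutions. Indeed, its span is the solution space of a quotient of $\D F$, and $F$ is not a solution of any proper quotient. Since $H_0$ acts faithfully on the solutions, no such $S$ exists. The Galois group of a quotient module is a quotient of $H_0$, so another application of Levi's theorem finishes the proof.
\end{proof}

\section{Periods of a family of K3 surfaces}\label{sec-k3}

Put
\begin{equation}\label{kappa}
\kappa(\theta,\phi)=(\cos^2\theta,\ \sin^2\theta,\ -\cos^2\phi,\ -\sin^2\phi),\qquad y(\kappa)=\sum_i\kappa_ix_i ,
\end{equation}
so that $\varpi=\iint|y(\kappa)|^{-1}d\theta\,d\phi$. Let $x^\circ$ be the configuration $x_1=x_2=(0,0,1)$, $x_3=x_4=0$. There $y(\kappa)=(0,0,1)$ for all complex $\theta,\phi$. We regard $\varpi$ as a holomorphic function on a complex neighbourhood $\Omega$ of $x^\circ$, so small that $y(\kappa)$ stays close to $(0,0,1)$ for $|\operatorname{Im}\theta|,|\operatorname{Im}\phi|\leq2$.

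\begin{prop}\label{prop-k3}
The module $\D\varpi$ is irreducible of rank $7$, and its Galois group has identity component $\SO_7$.
\end{prop}

\begin{proof}
Consider the double cover
\[
t^2=\kappa_1\kappa_2\kappa_3\kappa_4\,|y(\kappa)|^2
\]
of the plane $\{\sum\kappa_i=0\}\subset\mathbb P^3$. The conic $|y(\kappa)|^2=0$ is given by the Gram matrix of the vectors $x_i-x_4$, so a general conic arises in this way. For $x$ in a Zariski open set the branch sextic has $6+8$ nodes and no other singularities. The minimal resolution $S_x$ is then a K3 surface. The pull-back of a line and the fourteen exceptional curves span a non-degenerate sublattice of rank $15$ in $H^2(S_x,\mathbb Z)$. Its orthogonal complement is a variation of Hodge structure $T$ of rank $7$ and signature $(2,5)$, whose period domain has dimension five.

Take a small ball in the five-dimensional space of conics. If two of its points have the same period, parallel transport between them is a Hodge isometry preserving an ample class and the class of a line. By the Torelli theorem \cite[Chapter 7]{Hu} it comes from an isomorphism, and the two sextics are projectively equivalent. Only finitely many projective transformations preserve the union of the four lines. Hence the local period map has finite fibres, and its image is open.

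For a proper $\Q$-subgroup of $\SO(T)$, the period points whose Hodge circle lies in that subgroup form a real-analytic subset. It is nowhere dense, because the circles belonging to a component of the period domain generate the identity component of $\SO(2,5)$. So the Hodge group of $T_x$ is $\SO(T)$ for very general $x$. The identity component of the Zariski closure of the monodromy group is normal in this group \cite{DK3}, \cite[Theorem 1]{An}. It is non-trivial, since finite monodromy would make the period map constant by the theorem of the fixed part \cite[\S4.1]{DH}. It is therefore all of $\SO(T)$. The Gauss--Manin connection is regular, so its Galois group is the Zariski closure of its monodromy \cite{DE}. Thus the differential module $T_{\mathrm{dR}}$ of $T$ has the stated properties.

It remains to identify $T_{\mathrm{dR}}$ with $\D\varpi$. In the chart $\kappa_1+\kappa_2=1$ the holomorphic two-form is $d\kappa_1\wedge d\kappa_3/t$, and its class lies in $T_{\mathrm{dR}}$. For general $x\in\Omega$, map the torus $\operatorname{Im}\theta=2$, $\operatorname{Im}\phi=1$ to $S_x$ by \eqref{kappa} and
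\[
t=\sin\theta\cos\theta\sin\phi\cos\phi\,|y(\kappa)| .
\]
The image avoids the branch locus, and the form pulls back to $-4\,d\theta\wedge d\phi/|y(\kappa)|$. Moving the contours to the real axes, we find that its period is $-4\varpi\neq0$. Integration over this torus is a non-zero morphism from the irreducible module $T_{\mathrm{dR}}$ to functions. It is injective, and its image is $\D\varpi$.
\end{proof}

We also need to know which derivatives of $\varpi$ are non-zero. For $\kappa\in\Cc^4$ and $n\in\Cc^3$ write $\kappa\otimes n=(\kappa_1n,\ldots,\kappa_4n)$. The \textit{null collinear locus} is the irreducible cone
\[
\mathcal Z=\Big\{\kappa\otimes n:\ \sum\kappa_i=0,\ |n|^2=0\Big\}.
\]
For a vector $n=(n^x,n^y,n^z)$ put $n^\pm=\pm n^x+in^y$, so that $|n|^2=(n^z)^2-n^+n^-$. We write $k^+=(k_1^+,\ldots,k_4^+)$, and likewise $\partial^+=(\partial_1^+,\ldots,\partial_4^+)$, where $\partial_i=\partial_{x_i}$.

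\begin{lemma}\label{lem-nonzero}
If a homogeneous polynomial $g(k)$ does not vanish identically on $\mathcal Z$, then $g(\partial)\varpi\neq0$.
\end{lemma}

\begin{proof}
Choose a null vector $n_0$ with $n_0^+\neq0$ for which the polynomial $\kappa\mapsto g(\kappa\otimes n_0)$ is non-zero on $\sum\kappa_i=0$. Let $h(\kappa)$ be the polynomial with complex conjugate coefficients. Under the integral sign $\partial_i$ acts as $\kappa_i\partial_y$. Hence the value of $h(\partial^+)g(\partial)\varpi$ at $x_1=x_2=y$, $x_3=x_4=0$ is $q(\partial_y)|y|^{-1}$, where
\[
q(n)=(n^+)^{\deg g}\iint h(\kappa)\,g(\kappa\otimes n)\,d\theta\,d\phi .
\]
At $n=n_0$ the integral is positive, so $q$ is not divisible by $|n|^2$. Its harmonic part $q_0$ is therefore non-zero, and $q(\partial_y)|y|^{-1}$ is a non-zero multiple of $q_0(y)|y|^{-2\deg q-1}$.
\end{proof}

\section{Galois conjugates of four-point integrals}

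\subsection{Differential equations of Fourier integrals}

For $t\in\Cc^4$ let
\[
\Pi(t)=t_1t_2t_3t_4(t_1+t_2)(t_1+t_3)(t_1+t_4).
\]
The polynomial $\Pi(k^+)$ vanishes on all the real poles of elements of $\mathcal R$, but it does not vanish identically on $\mathcal Z$. In this section operators act on the nine differences $x_i-x_4$. Nothing is lost by this: a $\K$-linear relation between functions of these differences splits into relations whose coefficients depend only on them. For an operator $P$ with polynomial coefficients, let $\widehat P$ be its image under $\partial_x\mapsto ik$, $x\mapsto i\partial_k$.

\begin{lemma}\label{lem-fourier}
Let $F$ be a Fourier integral of a homogeneous $R\in\mathcal R$. Put $F_r=\Pi(\partial^+)^rF$ and $R_r=\Pi(k^+)^rR$. For all sufficiently large $r$:
\begin{enumerate}
\item $F_r$ is real-analytic outside a finite union $\Sigma$ of linear subspaces of codimension three, and $\D F_r$ has finite rank;
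\item if $PF_r=0$ on a non-empty open set, then $\widehat{qP}\,R_r=0$ in $\mathcal R$ for some polynomial $q(x)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A tempered distribution has finite order, so it is annihilated by a high power of any polynomial vanishing on its support \cite[Theorem 2.3.3]{Ho}. Thus, for large $r$, the function $R_r$ is continuous on $\R^9$ and $F_r$ is a non-zero constant times its Fourier transform.

We prove analyticity for every continuous homogeneous function $g(k)/\prod_{I\in\mathcal I}|k_I|^{2n}$, with $g$ a polynomial, by induction on the size of $\mathcal I$. Suppose first that the $k_I$ with $I\in\mathcal I$ have a non-trivial common zero. Then they vanish on $\epsilon\otimes\R^3$ for some non-zero $\epsilon\in\R^4$ with $\sum\epsilon_i=0$. The function is polynomial in the directions of this subspace, so its Fourier transform is supported on $\sum\epsilon_ix_i=0$. Otherwise $\sum_{I\in\mathcal I}|k_I|^{2n}$ is the symbol of an elliptic operator. Multiplication by it yields a sum of functions with smaller $\mathcal I$, and analytic elliptic regularity completes the induction.

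By Bernstein's theorem \cite{Be}, the Laurent coefficients of the complex powers of a non-negative polynomial are holonomic distributions. Holonomicity is preserved by multiplication by polynomials and by the Fourier transform. Hence $F_r$ is holonomic, which gives the finiteness of the rank.

Finally, $\R^9\setminus\Sigma$ is connected, so in (2) the distribution $PF_r$ is supported on $\Sigma$. It is annihilated by some polynomial $q\neq0$, and we take Fourier transforms.
\end{proof}

\subsection{The residue at null collinear momenta}\label{sec-res}

We introduce coordinates adapted to $\mathcal Z$. With $\kappa=\kappa(\theta,\phi)$ as in \eqref{kappa}, let
\[
f^\pm=(-\tan\theta,\ \cot\theta,\ \mp\tan\phi,\ \pm\cot\phi).
\]
These vectors satisfy
\begin{equation}\label{orth}
\sum\kappa_i=\sum\kappa_if_i^\pm=\sum\kappa_i(f_i^\pm)^2=0,\qquad\sum\kappa_if_i^+f_i^-=2 .
\end{equation}
In terms of nine variables $\tau,\theta,\phi,\zeta,\xi,\sigma_1,\ldots,\sigma_4$, set
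\[
\eta=\frac1{4\tau^2\xi}\sum_i\frac{\sigma_i}{\kappa_i},\qquad z_i=\zeta+\xi f_i^++\eta f_i^-,
\]
and
\begin{equation}\label{coords}
k_i^+=\tau\kappa_i,\qquad k_i^z=\tau\kappa_iz_i,\qquad k_i^-=\tau\kappa_iz_i^2-\frac{\sigma_i}{\tau\kappa_i}.
\end{equation}
Then $\sum k_i=0$ by \eqref{orth}, and
\begin{equation}\label{products}
|k_i|^2=\sigma_i,\qquad 2k_i\cdot k_j=-\tau^2\kappa_i\kappa_j(z_i-z_j)^2+\frac{\kappa_j}{\kappa_i}\sigma_i+\frac{\kappa_i}{\kappa_j}\sigma_j .
\end{equation}
At $\sigma=0$ the three remaining denominators are
\begin{equation}\label{stu}
|k_1+k_2|^2=-\tau^2\xi^2,\quad |k_1+k_3|^2=\tau^2\xi^2\sin^2(\theta-\phi),\quad |k_1+k_4|^2=\tau^2\xi^2\cos^2(\theta-\phi).
\end{equation}
The trigonometric factors here divide $\Pi(\kappa)^2$, because
\[
\kappa_1+\kappa_3=-\sin(\theta+\phi)\sin(\theta-\phi),\qquad \kappa_1+\kappa_4=\cos(\theta+\phi)\cos(\theta-\phi).
\]
As a polynomial in $\xi,\eta,\sigma$, the vector $k$ has constant term $\tau\kappa\otimes n(\zeta)$, where
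\[
n(\zeta)=\Big(\frac{1-\zeta^2}2,\ \frac{1+\zeta^2}{2i},\ \zeta\Big).
\]
Points of this form are Zariski dense in $\mathcal Z$.

The Jacobian of \eqref{coords} is block triangular. Put $\mu=\sin\theta\cos\theta\sin\phi\cos\phi$. Up to non-zero constants, the components $+$, $z$ and $-$ of $k_1,k_2,k_3$ contribute
\[
\tau^2\mu\,d\tau\,d\theta\,d\phi,\qquad \tau^3\mu\,d\zeta\,d\xi\,d\eta,\qquad \frac{d\sigma_1\,d\sigma_2\,d\sigma_3}{\tau^3\kappa_1\kappa_2\kappa_3}.
\]
In the product we may replace $d\eta$ by $d\sigma_4/(4\tau^2\kappa_4\xi)$. Since $\mu^2=\kappa_1\kappa_2\kappa_3\kappa_4$, we get
\begin{equation}\label{jac}
d^9k=\mathrm{const}\cdot d\tau\,d\theta\,d\phi\,d\zeta\ d^4\sigma\,\frac{d\xi}\xi .
\end{equation}

\begin{defi}
Fix $\tau\neq0$, $\zeta$, and $\theta,\phi$ with $\Pi(\kappa)\neq0$. Choose $\delta>0$ so small that the $|k_1+k_j|^2$, $j=2,3,4$, have no zeros for $|\xi|=1$, $|\sigma_i|\leq\delta|\tau|^2$. For $R\in\mathcal R$ and an entire function $E(k)$ put
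\[
\Res(ER)=\frac1{(2\pi i)^5}\oint_{|\xi|=1}\frac{d\xi}\xi\oint_{|\sigma_i|=\delta|\tau|^2}ER\ d^4\sigma .
\]
The \textit{even residue} $\overline R$ is the average of $\Res R$ at $(\theta,\phi)$ and at $(\theta,-\phi)$.
\end{defi}

By Cauchy's theorem, the residue vanishes if $R$ lacks one of the denominators $|k_i|^2$.

\begin{lemma}\label{lem-res}
Let $B$ be an invariant of degree $-6$ or $-8$, and let $E$ be entire. Then
\[
\Res(EB)=E\big(\tau\kappa\otimes n(\zeta)\big)\Res B .
\]
In degree $-6$ we have $\Res B=0$. In degree $-8$, $\Res B$ depends only on $\theta,\phi$, and $\Pi(\kappa)^r\Res B$ is a trigonometric polynomial for large $r$. Moreover, $\overline B$ is a homogeneous rational function of $\kappa$ of degree zero whose denominator is a power of $\Pi(\kappa)$.
\end{lemma}

\begin{proof}
The substitution $(\xi,\sigma)\mapsto(t\xi,t^2\sigma)$, with $|t|=1$, preserves the contour and sends $\eta$ to $t\eta$. By \eqref{products} it multiplies every scalar product by $t^2$. It therefore multiplies $B\,d^4\sigma\,d\xi/\xi$ by $t^{8+\deg B}$. The Taylor expansion of $E$ in $\xi,\eta,\sigma$ involves only non-negative powers of $t$, and its term in $t^0$ is $E(\tau\kappa\otimes n(\zeta))$. Only terms of total weight zero contribute to the integral. This proves the first two claims.

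Let $\deg B=-8$. Then $B$ does not involve $\zeta$, and rescaling $\sigma$ removes $\tau$. The integral over $\sigma$ extracts a Taylor coefficient at $\sigma=0$. By \eqref{products} and \eqref{stu}, its denominator divides a power of $\xi\,\Pi(\kappa)$. Finally, $\Res B$ has period $\pi$ in each variable. It is unchanged by $(\theta,\phi)\mapsto(-\theta,-\phi)$, which is compensated by $\xi\mapsto-\xi$. So $\Pi(\kappa)^r\overline B$ is a polynomial in $\cos^2\theta=\kappa_1/(\kappa_1+\kappa_2)$ and $\cos^2\phi=-\kappa_3/(\kappa_1+\kappa_2)$.
\end{proof}

\subsection{A criterion for the appearance of K3 periods}

\begin{prop}\label{prop-crit}
Let $R=\sum_jg_jB_j$ be homogeneous, where the $g_j$ are homogeneous polynomials and the $B_j$ are invariants of degree $-6$ or $-8$. Suppose that $\overline R$ is not identically zero. Then, for every Fourier integral $F$ of $R$ and all sufficiently large $r$, the module $\D F_r$ has finite rank and admits $\D\varpi$ as a quotient.
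\end{prop}

\begin{proof}
We replace $\R^9$ in \eqref{fourier} by another contour. Let $\Gamma$ be the image under \eqref{coords} of the set
\[
\operatorname{Im}\theta=2,\quad\operatorname{Im}\phi=1,\quad|\zeta|=|\xi|=1,\quad\tau=i\rho/\zeta,\quad|\sigma_i|=\delta\rho^2,\quad0<\rho<\infty,
\]
with $\theta,\phi$ taken modulo $2\pi$. This is a cone over a compact eight-dimensional torus, and $k$ is proportional to $\rho$. For small $\delta$ it avoids all poles of elements of $\mathcal R$. On $\Gamma$ we have $ik\cdot x^\circ=i(k_1^z+k_2^z)=i\tau\zeta=-\rho$. After shrinking $\Omega$, the function $e^{ik\cdot x}$ thus decays exponentially along $\Gamma$ for all $x\in\Omega$.

For $Q\in\mathcal R$, the integral of $Qe^{ik\cdot x}d^9k$ over the part $\rho\geq\rho_0$ of $\Gamma$ is the sum of a Laurent series in $\rho_0$ and a multiple of $\log\rho_0$. Let $\Phi(Q)$ be its constant term, a holomorphic function on $\Omega$. Clearly $\Phi(ikQ)=\partial_x\Phi(Q)$. By Stokes' theorem, $\Phi(i\partial_kQ)-x\Phi(Q)$ is the constant term of an integral over $\rho=\rho_0$. Expanding the exponential shows that this is a polynomial in $x$. Consequently
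\begin{equation}\label{intertwine}
P\,\Phi(Q)-\Phi(\widehat PQ)\in\Cc[x]
\end{equation}
for every operator $P$ with polynomial coefficients.

We now compute $\Phi(R_r)$, using \eqref{jac}. Integrating over $\sigma$ and $\xi$ gives, by Lemma \ref{lem-res}, a non-zero constant times
\[
\Pi(\tau\kappa)^r\,(\Res R)\ e^{i\tau\,n(\zeta)\cdot y(\kappa)} .
\]
For large $r$ this is entire in $\theta$ and $\phi$, so we may move both contours to the real axis. The symmetry $\phi\mapsto-\phi$ then allows us to replace $\Res R$ by $\overline R$. By the same lemma, for large $r$,
\[
g(k)=\Pi(k^+)^r\sum_jg_j(k)\,\overline{B_j}(k^+)
\]
is a homogeneous polynomial whose value at $\tau\kappa\otimes n(\zeta)$ is $\Pi(\tau\kappa)^r\overline R$. In particular $g$ does not vanish identically on $\mathcal Z$. Writing $\zeta=e^{i\psi}$, we have
\[
\int_0^{2\pi}\!\!\int_0^\infty e^{i\tau\,n(\zeta)\cdot y}\,d\rho\,d\psi=\int_0^{2\pi}\frac{d\psi}{y^z-iy^x\sin\psi-iy^y\cos\psi}=\frac{2\pi}{|y|}
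\]
for $y$ near $(0,0,1)$. It follows that $\Phi(R_r)$ is a non-zero constant times $\varpi'=g(\partial)\varpi$. By Lemma \ref{lem-nonzero} we have $\varpi'\neq0$, so $\varpi'$ generates the irreducible module $\D\varpi$.

Suppose that $PF_r=0$. By Lemma \ref{lem-fourier} and \eqref{intertwine}, $qP\varpi'$ is a polynomial for some $q\neq0$. An irreducible module of rank seven contains no non-zero rational function, so $P\varpi'=0$. Hence $PF_r\mapsto P\varpi'$ is a well-defined surjection $\D F_r\to\D\varpi$.
\end{proof}

\begin{cor}\label{cor-star}
The integral $X$ of \eqref{star} is not of closed form.
\end{cor}

\begin{proof}
Up to a constant, $X$ is a Fourier integral of $\prod_i|k_i|^{-2}$, whose residue is $1$. Apply Proposition \ref{prop-crit}, Proposition \ref{prop-k3} and Lemma \ref{lem-galois}.
\end{proof}

\begin{rmk}
The four-body term of $L_{3,0}$ is a Fourier integral of an invariant of degree $-6$, so its residue vanishes. The obstruction is therefore absent at 2PN order, in agreement with \cite{HSB2}. At 3PN order the velocities can be contracted with two of the momenta, and this is what allows invariants of degree $-8$ in \eqref{RW}.
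\end{rmk}

\section{The four-body term: proof of Theorem 1}

\subsection{Reduction to null velocities}

We take $\tau=1$ throughout this section. For $w\in\Cc^4$ define
\[
\mathcal E(\theta,\phi;w)=\sum_{i,j,l,n}w_iw_j\kappa_l\kappa_n\Res B_{ijln}.
\]
By \eqref{RW} and Lemma \ref{lem-res},
\begin{equation}\label{resW}
\Res R_W(k,v)=\mathcal E(\theta,\phi;w),\qquad w_i=v_i\cdot n(\zeta).
\end{equation}
This remains true when $v$ is a polynomial function of $k$, provided that on the right it is evaluated at $\kappa\otimes n(\zeta)$.

Let $\nu=(1,i,0)$. Then $|\nu|^2=0$ and $\nu\cdot n=n^+$ for every $n$; in particular $\nu\cdot n(\zeta)=1$. We may therefore compute $\mathcal E$ using the null velocities $v_i=w_i\nu$, for which $\gamma_i=1$ and $k_i\cdot v_i=\kappa_iw_i$.

\begin{lemma}\label{lem-amp}
Suppose that $\sum\kappa_iw_i=\sum\kappa_iw_i^2=0$. Put $a=\xi f^++\lambda w$ and $b=\xi f^+-\lambda w$, and write $a_{ij}=a_i-a_j$, $b_{ij}=b_i-b_j$. Then, for a universal constant $C''\neq0$,
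\[
\mathcal E(\theta,\phi;w)=C''\,[\lambda^2]\,M,\qquad M=\frac{(\kappa_1\kappa_2\kappa_3\kappa_4)^2}{s_2s_3s_4}\sum_{i<j}b_{ij}^4a_{ln}^4,
\]
where $\{l,n\}$ is the complement of $\{i,j\}$ and $s_j=-\kappa_1\kappa_ja_{1j}b_{1j}$.
\end{lemma}

\begin{proof}
We may take $\zeta=0$. Since $\sum k_i\cdot v_i=0$ identically in $\xi$ and $\sigma$, Lemma \ref{lem-trees} applies, and $R'$ has no residue. For small $\lambda$ the function $\mathcal T$ is holomorphic on the polydisc in $\sigma$, and $p_i^2=\sigma_i-\lambda^2\kappa_i^2w_i^2$. By Cauchy's formula, the integral over $\sigma$ evaluates $\mathcal T$ at $\sigma_i=\lambda^2\kappa_i^2w_i^2$. At this point all the $p_i$ are null, and $\eta=0$.

Describe a four-vector $p$ by its components $(p^+,\,p^z+p^0,\,p^z-p^0,\,p^-)$. Its square is the product of the middle two minus the product of the outer two. Then \eqref{kin} and \eqref{coords} give
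\[
p_i=\kappa_i(1,a_i,b_i,a_ib_i),\qquad u_i=(0,1,-1,b_i-a_i)=e_i-e_i',
\]
where $e_i=(0,1,0,b_i)$ and $e_i'=(0,0,1,a_i)$. The planes spanned by $p_i,e_i$ form part of one ruling of the null quadric, and those spanned by $p_i,e_i'$ part of the other. Since $e_i\cdot e_i'=\frac12$, the metric $\mathsf g$ equals $2(e_i\otimes e_i'+e_i'\otimes e_i)$ up to a pure gauge tensor. Hence, again up to pure gauge,
\[
\varepsilon_i=e_i\otimes e_i+e_i'\otimes e_i' .
\]
We have $2p_i\cdot p_j=-\kappa_i\kappa_ja_{ij}b_{ij}$, $e_i\cdot e_j=0$ and $2p_i\cdot e_j=\kappa_ib_{ij}$. Thus $Z_{ij}=\frac14\kappa_i\kappa_jb_{ij}^2$ for the vectors $e$, and likewise $Z_{ij}=\frac14\kappa_i\kappa_ja_{ij}^2$ for the vectors $e'$. Summing \eqref{mhv} over the six assignments of helicities gives $\mathcal T=4^{-4}C'M$. As $M$ is homogeneous of degree two in $(\xi,\lambda)$, its coefficient of $\lambda^2$ is independent of $\xi$, and the last integration is trivial.
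\end{proof}

\subsection{The residue does not vanish}

\begin{prop}\label{prop-calc}
Let $w=f^+(\theta,\phi)$. Put $\alpha=\sin^2(\theta+\phi)$, $\beta=\sin^2(\theta-\phi)$ and $h(t)=1+t^4+(1-t)^4$. Then
\begin{align}
\frac{\mathcal E(\theta,\phi;w)}{C''}&=\frac{2h(\beta)}{\beta(1-\beta)},\label{sheet1}\\
\frac{\mathcal E(\theta,-\phi;w)}{C''}&=-\frac{56\big(1+\alpha^3\beta+(1-\alpha)^3(1-\beta)\big)}{\alpha(1-\alpha)}
-\frac{2h(\alpha)}{\alpha(1-\alpha)}\Big(1+\frac\beta\alpha+\frac{1-\beta}{1-\alpha}\Big).\label{sheet2}
\end{align}
The sum of these two expressions is not identically zero.
\end{prop}

\begin{proof}
By \eqref{orth}, Lemma \ref{lem-amp} applies at both points. Let $(\mu_1,\ldots,\mu_4)=(\cos\theta,\sin\theta,\cos\phi,\sin\phi)$. The numerator of $M$ is $\sum_{i<j}(\mu_i\mu_jb_{ij})^4(\mu_l\mu_na_{ln})^4$, and the numbers $\mu_i\mu_j(f_i^\pm-f_j^\pm)$ are as follows:
\[
\begin{array}{c|c|c|c|c|c}
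12&34&13&24&14&23\\ \hline
-1&\mp1&-\sin(\theta\mp\phi)&\mp\sin(\theta\mp\phi)&\mp\cos(\theta\mp\phi)&\cos(\theta\mp\phi)
\end{array}
\]

At $(\theta,\phi)$ we have $a=(\xi+\lambda)f^+$ and $b=(\xi-\lambda)f^+$. The numerator is $2h(\beta)(\xi^2-\lambda^2)^4$, and $s_2s_3s_4=-\beta(1-\beta)(\xi^2-\lambda^2)^3$. This gives \eqref{sheet1}.

Changing the sign of $\phi$ fixes $\kappa$ and exchanges $f^+$ with $f^-$. So at $(\theta,-\phi)$, with the same $w$, we have $a=\xi f^-+\lambda f^+$ and $b=\xi f^--\lambda f^+$. By the table, the numerator is the sum of $(U\xi+V\lambda)^8+(U\xi-V\lambda)^8$ over the three pairs
\[
(U^2,V^2)=(1,1),\quad(\alpha,\beta),\quad(1-\alpha,1-\beta).
\]
It equals
\[
2h(\alpha)\xi^8+56\big(1+\alpha^3\beta+(1-\alpha)^3(1-\beta)\big)\xi^6\lambda^2+O(\lambda^4).
\]
The denominator is
\[
s_2s_3s_4=-(\xi^2-\lambda^2)(\alpha\xi^2-\beta\lambda^2)\big((1-\alpha)\xi^2-(1-\beta)\lambda^2\big),
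\]
and expanding the quotient gives \eqref{sheet2}.

The variables $\alpha$ and $\beta$ are independent. The right side of \eqref{sheet2} is a polynomial in $\beta$, whereas that of \eqref{sheet1} has a pole at $\beta=0$. So the two cannot cancel.
\end{proof}

\begin{rmk}
At $\lambda=0$ we obtain
\[
M=\frac{2(s_2^4+s_3^4+s_4^4)}{s_2s_3s_4}=4\Big(\frac{s_3s_4}{s_2}+\frac{s_2s_4}{s_3}+\frac{s_2s_3}{s_4}\Big).
\]
On the locus where all $|k_i|^2$ vanish, this is proportional to the symmetrization of $(k_1\cdot k_3)(k_2\cdot k_4)/|k_1+k_2|^2$. The latter is the amputated integrand of the 2PN integral \cite[(17)]{HSB1}, which was derived in a different gauge. This gives an independent check of the static limit of our computation.
\end{rmk}

\subsection{Construction of the operator}

\begin{proof}[Proof of Theorem \ref{thm1}]
The first assertion is Proposition \ref{prop-k3}. Regard $v$, $k$ and $\partial$ as vectors with twelve components. For a complex antisymmetric $12\times12$ matrix $J$ define
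\[
\Theta_J\Big(\sum_{i,j=1}^{12}W_{ij}(x)v^iv^j\Big)=\sum_{i,j=1}^{12}(J\partial)^i(J\partial)^jW_{ij}.
\]
Since $(J\partial)\cdot\partial=0$, this operator annihilates $v\cdot\partial\Lambda$ for every $\Lambda$ linear in $v$. The function $\Theta_JW$ is a Fourier integral of $R(k)=-R_W(k,Jk)$, which by \eqref{RW} has the form required in Proposition \ref{prop-crit}.

By Proposition \ref{prop-calc} we can choose $\theta,\phi$ with $\Pi(\kappa)\neq0$ such that $\mathcal E(\theta,\phi;w)+\mathcal E(\theta,-\phi;w)\neq0$ for $w=f^+(\theta,\phi)$. Let $k_*=\kappa\otimes n(0)$ and $v_*=w\otimes\nu$, so that $v_*\cdot k_*=\sum\kappa_iw_i=0$. Choose $\ell\in\Cc^{12}$ with $\ell\cdot k_*=1$, and set
\[
Jk=(\ell\cdot k)\,v_*-(v_*\cdot k)\,\ell .
\]
Then $J$ is antisymmetric and $Jk_*=v_*$. By \eqref{resW}, the even residue $\overline R$ is non-zero at $k_*$. Proposition \ref{prop-crit} shows that
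\begin{equation}\label{Theta}
\Theta=\Pi(\partial^+)^r\,\Theta_J
\end{equation}
has the two stated properties for large $r\geq1$. The last assertion follows from Lemma \ref{lem-galois}.
\end{proof}

\section{Changes of variables: proof of Theorem 2}

Let $D=\sum_av_a\cdot\partial_{x_a}$ be the time derivative along free motion. The functions $\delta_n$ in \eqref{change} are arbitrary. However, if they transform equations of closed form into equations of closed form, they must be of closed form themselves. This rests on the classical fact that the equation for Killing tensors is of finite type.

\begin{lemma}\label{lem-killing}
Let $\Lambda(x,v)$ be a polynomial in $v$ with analytic coefficients. If $D\Lambda$ is of closed form, then so is $\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is homogeneous of degree $d$ in $v$. The operators $D$ and $\sum_ax_a\cdot\partial_{v_a}$ generate an action of $\mathfrak{sl}_2$ on the polynomials in $(x,v)$ of any given total degree. In a finite-dimensional representation the lowering operator is injective on vectors of weight one. Hence $D$ is injective on polynomials of degree $d+1$ in $x$ and degree $d$ in $v$.

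Apply this to the Taylor expansion of $\Lambda$ at an arbitrary point. It shows that the derivatives of order $d+1$ of the coefficients of $\Lambda$ are linear combinations, with constant coefficients, of the derivatives of order $d$ of the coefficients of $D\Lambda$. We recover $\Lambda$ from them by taking finitely many primitives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We work modulo $c^{-8}$. Write the new equations as $\ddot x'=A'(x',\dot x')$, with $A'=\sum G^nA_n'$, and suppose that $A_1',A_2',A_3'$ are of closed form. Let $\delta=\sum G^n\delta_n$, and let $\widetilde D=D+A\cdot\partial_v$ be the time derivative along \eqref{eom}. Then
\[
A'(x+\delta,\,v+\widetilde D\delta)=A+\widetilde D^2\delta .
\]
Comparing coefficients of $G^n$ gives
\begin{equation}\label{recursion}
A_n'=A_n+D^2\delta_n+Q_n,
\end{equation}
where $Q_n$ is a polynomial in $v$ and in the derivatives of the $A_j$, $A_j'$, $\delta_j$ with $j<n$. The accelerations $A_1$ and $A_2$ are elementary, because $L_1$ and $L_2$ are. By \eqref{recursion} and Lemma \ref{lem-killing}, first $\delta_1$ and then $\delta_2$ are of closed form. Therefore $A_3+D^2\delta_3$ is of closed form.

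Consider the component of $A_3$ belonging to the first body. The iterative solution of the Euler--Lagrange equations contributes elementary terms, built from $L_1$ and $L_2$. Apart from these, the component is
\[
\frac{\mathsf M(v_1)}{m_1}\Big(c^{-4}\,\partial_1L_{3,0}+c^{-6}\big(\partial_1L_{3,1}-D\,\partial_{v_1}L_{3,1}\big)\Big).
\]
Here $\mathsf M=1+O(c^{-2})$ is a matrix, polynomial in $v_1$, which comes from the kinetic term of \eqref{lagr}. The division by $m_1$ is a division of polynomials in the masses, and makes sense also for $m_1=0$.

Take the coefficient of $c^{-4}$ in $A_3+D^2\delta_3$ and set $v=0$. Since $L_{3,0}$ does not depend on $v$, this shows that $m_1^{-1}\partial_1L_{3,0}$ is of closed form. Next take the coefficient of $c^{-6}$, its part quadratic in $v$, and its $+$ component. We find that
\[
m_1^{-1}\,\partial_1^+L_{3,1}+D\Lambda
\]
is of closed form for some $\Lambda$ linear in $v$. Set $v_a=0$ for $a>4$ and apply $\partial_2^+\partial_3^+\partial_4^+\Theta_J$. The term $D\Lambda$ disappears. So does every term of $L_{3,1}$ which does not involve all of the bodies $1,2,3,4$. As $L_{3,1}$ has degree four in the masses, what remains is
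\[
m_2m_3m_4\ \partial_1^+\partial_2^+\partial_3^+\partial_4^+\,\Theta_JW .
\]
By \eqref{Theta}, further differentiation shows that $\Theta W$ is of closed form. This contradicts Theorem \ref{thm1}.
\end{proof}

\begin{rmk}
Two questions are left open. The first is whether the periods of the surfaces $S_x$, together with the operations of Definition \ref{closed}, suffice to express $W$. We have only computed the part of $W$ which is seen by the residue. The second is the case $N=3$. There every term of order $G^3$ has a repeated mass, and when two of the four points coincide the integral \eqref{varpi} degenerates to a complete elliptic integral. We do not know whether this elliptic integral survives in the 3PN equations of three bodies.
\end{rmk}

\end{document}
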